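\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathbf A}
\newcommand{\U}{\mathsf U}
\newcommand{\ep}{\varepsilon}
\newcommand{\cu}{\square}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dv}{div}

\title{\bf\Large The integer quantum Hall effect on Poisson point clouds,\\ down to the percolation threshold}
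\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the integer quantum Hall effect for the graph Laplacian of a planar Poisson point cloud in a weak constant magnetic field, at every supercritical intensity. The graph is unweighted, so its geometry is the only disorder. Between the Landau levels of the homogenized operator, the spectrum is pure point and the Hall conductance takes the values $0,1,2,\ldots$ in turn. Near each level, the mean square displacement is unbounded. In a half-plane, the infinite cluster carries absolutely continuous spectrum. The proof combines stochastic homogenization with a unique continuation principle for graphs with generic fluxes.
\end{abstract}

\section{Introduction}

\subsection{Motivation and overview}

This paper concerns the spectrum and the long-time quantum dynamics of an infinite random geometric graph. The vertices form a Poisson process of intensity $\lambda$ in $\R^2$, and two of them are joined when their distance is at most one. We assume only that $\lambda$ exceeds the percolation threshold $\lambda_c$.

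Armstrong and Venkatraman~\cite{AV} developed quantitative homogenization for this graph throughout the supercritical phase. Their aim was to understand the spectrum of the graph Laplacian on sparse point clouds, and in~\cite{AV2} they obtained convergence rates for the eigenvalues of large bounded domains. Such results compare the graph with Euclidean space over a finite range of scales. They do not determine the spectral type of the infinite cluster, or what happens as time tends to infinity at a fixed energy. These are the questions of \emph{quantum percolation}. We address them for the magnetic graph Laplacian, the simplest of the connection Laplacians used in data analysis~\cite{SiWu}.

For a disordered planar system in a magnetic field, the expected picture is the integer quantum Hall effect~\cite{Ha}: intervals of localized states with constant integer Hall conductance, separated by delocalized states. The index theory behind it is due to~\cite{BES,ASS,AG}. Germinet, Klein and Schenker~\cite{GKS} proved delocalization for random Landau Hamiltonians, and Becker and Han~\cite{BH} treated weakly disordered lattices in a weak field. Those proofs start from a clean operator with known spectral gaps and add a random potential. A Poisson cloud near $\lambda_c$ is not a perturbation of any clean operator. Simulations nevertheless show topological phases on random point sets~\cite{AgSh} and Landau levels without crystalline order~\cite{SIPO}. They also suggest that topological phases can survive down to the percolation threshold~\cite{SWPO}.

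We prove this picture for every $\lambda>\lambda_c$ and every sufficiently small field $B>0$. In outline, the results are the following.
\begin{itemize}
\item Theorem~\ref{t.loc} gives Anderson localization between the homogenized Landau levels.
\item Theorem~\ref{t.hall} shows that the Hall conductance is exactly $n$ between the $n$th level and the next.
\item Theorem~\ref{t.bulk} gives dynamical delocalization near each level.
\item Theorem~\ref{t.edge} gives absolutely continuous spectrum on the infinite cluster of a half-plane.
\end{itemize}
Below $\lambda_c$ the operator is a direct sum of finite matrices. The threshold for the weak-field quantum Hall effect is therefore exactly the percolation threshold.

Homogenization supplies the Landau levels and the first step of a multiscale analysis in the style of~\cite{FS,Sp}. The main obstacle is the control of resonances. There is no random potential to average over. Moreover, the cluster carries finitely supported eigenfunctions, so both the Wegner estimate and unique continuation fail in their usual forms. Our substitute is Lemma~\ref{l.uc}: for generic energy and fluxes, a solution which vanishes on a sufficiently dense set of vertices vanishes identically in a smaller square. We apply it to the vertices from which a triangle hangs. At such a vertex, the flux through the triangle acts as a continuously distributed potential. This yields a Wegner estimate outside a sparse family of finite islands, and we run the iteration in a seminorm which ignores the islands.

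Several ingredients have precedents. The combination of unique continuation with ``free sites'' goes back to Bourgain and Kenig~\cite{BK}, although both take a different form here. Wegner estimates for independent fluxes on $\Z^2$ are in~\cite{EH}, and the counting in Lemma~\ref{l.uc} resembles Aomoto's work on trees~\cite{Ao}. Index theorems on Delone sets are in~\cite{BP}, and homogenization is applied to topological Anderson insulators in~\cite{Bal}. Absolutely continuous edge spectrum is known in a spectral gap~\cite{FGW,BW} and, by recent work of Becker and Yang~\cite{BY}, in a mobility gap. We give a fixed-energy proof adapted to the cluster, using a compactness argument in the spirit of~\cite{Pu}.

\subsection{Problem formulation and statements of the main results}

Let $\eta$ be a Poisson process on $\R^2$ of intensity $\lambda>\lambda_c$. We write $x\sim y$ if $0<|x-y|\le1$, and $\eta_*$ for the infinite component. Sums over $x\sim y$ run over ordered pairs. Given $B>0$, put
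\[
x\wedge y:=x_1y_2-x_2y_1,\qquad \theta_{xy}:=\tfrac B2\,x\wedge y,\qquad \nabla_Bu(x,y):=e^{-i\theta_{xy}}u(y)-u(x).
\]
We write $\nabla u$ for $\nabla_0u$. The (normalized) magnetic graph Laplacian is
\begin{equation}\label{e.H}
Hu(x):=-\frac1{\deg x}\sum_{y\sim x}\nabla_Bu(x,y).
\end{equation}
It acts on $\ell^2(\eta_*)$ with inner product $\langle v,u\rangle=\sum_x\deg(x)\overline{v(x)}u(x)$. It satisfies $0\le H\le2$ and $\langle v,Hu\rangle=\frac12\sum_{x\sim y}\overline{\nabla_Bv}\,\nabla_Bu$. We denote by $\delta_x$ the normalized indicator of $x$, and set $T(x,y):=\langle\delta_x,T\delta_y\rangle$ for an operator $T$. The spatial spread of $T$ is measured by
\[
\M_q(T):=\E\sum_{x\in\eta_*\cap[0,1)^2}\ \sum_{y\in\eta_*}|x-y|^q\,|T(x,y)|^2 .
\]
The Fermi projection is $P_E:=1_{(-\infty,E]}(H)$. Let $X_1,X_2$ be the position operators. The \emph{Hall conductance} of a spectral projection $P$ with $\M_2(P)<\infty$ is
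\begin{equation}\label{e.kubo}
\sigma(P):=-4\pi\Im\E\sum_{x\in\eta_*\cap[0,1)^2}\bigl\langle(X_1-x_1)P\delta_x,\,P(X_2-x_2)P\delta_x\bigr\rangle .
\end{equation}
This is the Kubo formula: $2\pi i$ times the trace per unit area of $P[[X_1,P],[X_2,P]]$.

Let $\mathsf D=\mathsf D(\lambda)>0$ be the homogenized diffusivity, defined in Section~\ref{ss.coef}. The Landau levels, in units of $B$, are $e_n:=(2n-1)\mathsf D$ for $n\ge1$, and we put $e_0:=0$. Fix an integer $N\ge1$ and $\delta\in(0,\mathsf D/2)$. Define the \emph{plateaus} and the \emph{bands} by
\[
J_n:=B\,[e_n+\delta,\,e_{n+1}-\delta]\quad(0\le n\le N),\qquad I_n:=B\,[e_n-\delta,\,e_n+\delta]\quad(1\le n\le N).
\]
\emph{There exists $B_0(\lambda,N,\delta)>0$ such that the next four theorems hold for every $B\in(0,B_0]$.}

\begin{theorem}[Localization]\label{t.loc}
Let $0\le n\le N$. Almost surely, the range of $1_{J_n}(H)$ is spanned by eigenfunctions $\psi$ satisfying $|\psi(x)|\le C_\psi\exp(-c_\psi|x|^{1/2})$ with $c_\psi>0$. Moreover, $\sup_{E\in J_n}\M_3(P_E)<\infty$.
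\end{theorem}

\begin{theorem}[Hall plateaus]\label{t.hall}
For $0\le n\le N$ and every $E\in J_n$, we have $\sigma(P_E)=n$.
\end{theorem}

\begin{theorem}[Delocalization]\label{t.bulk}
Let $1\le n\le N$. Then $\sup_{E\in I_n}\M_3(P_E)=\infty$. If $f\in C_c^\infty(\R;\R)$ equals one near $I_n$, then
\[
\lim_{T\to\infty}\frac1T\int_0^T\M_2\bigl(e^{-itH}f(H)\bigr)\,dt=\infty .
\]
\end{theorem}

For the last result, let $H^+$ be the operator~\eqref{e.H} for the graph of $\eta\cap\{x_2>0\}$, restricted to the union of its infinite components.

\begin{theorem}[Extended states]\label{t.edge}
Almost surely, the absolutely continuous spectrum of $H^+$ contains $J_1\cup\dots\cup J_N$.
\end{theorem}

\begin{remark}
The plateaus are not spectral gaps. The cluster contains arbitrarily long chains of vertices of degree two, so the spectrum of $H$ is all of $[0,2]$. We do not estimate $B_0$, and we do not prove that the mean square displacement is bounded on the plateaus. Our method says nothing about $B=0$.
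\end{remark}

Throughout, $\ep:=\sqrt B$ is small. Constants $C,c>0$ may depend on $(\lambda,N,\delta)$ but not on $\ep$, except in almost sure statements at fixed $B$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\ep^q)$ for every $q$. We write
\[
Q_r(a):=a+[-r,r)^2,\qquad Q_r:=Q_r(0),\qquad \cu_b:=\ep^{-1}\bigl(b+[0,1)^2\bigr),\qquad\langle b\rangle:=1+|b| .
\]
We set $\|u\|_A:=\|1_Au\|$ and denote Schatten norms by $\|\cdot\|_{S_p}$. Translating $\eta$ conjugates $H$ by a unimodular function, so gauge invariant quantities are stationary.

\section{Large-scale geometry of the cluster}

\subsection{Minimal scales}

Call a square of side $s$ \emph{well-connected} if the graph induced on it has exactly one component of diameter greater than $s/100$, and this component comes within $s/100$ of every point of the square. For $s=3^k$ this fails with probability at most $e^{-cs}$; see~\cite{Pe} and~\cite[Proposition 2.2]{AV}. For $a\in\R^2$, let $k\ge0$ be minimal such that, for all $l\ge k$, the square of side $3^l$ centered at $\lfloor a\rfloor$ is well-connected and contains at most $2\lambda9^l$ points. Then $\X(a):=100\cdot3^k$ has exponential tails. The large components of these squares are nested, so they lie in $\eta_*$. Hence, for every $r\ge\X(a)$:
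\begin{itemize}
\item[(G1)] $Q_r(a)$ contains at most $Cr^2$ points, and $Q_{r/50}(a)$ meets $\eta_*$.
\item[(G2)] The points of $Q_{r/10}(a)$ whose components have diameter at least $r$ belong to $\eta_*$, and any two of them are joined by a path in $Q_r(a)$.
\end{itemize}

A $\Z^2$-stationary field $\xi(a)$ is \emph{quasi-local} if it has bounded moments of all orders and if $\xi(a)$ agrees with a function of $\eta\cap Q_r(a)$ outside an event whose probability is $O(r^{-q})$ for every $q$. The field $\X$ is an example. For every square $Q$ and $\kappa>0$, such a field satisfies
\begin{equation}\label{e.lln}
\Bigl|\frac1{|Q|}\int_Q\xi(a/\ep)\,da-\E\int_{[0,1)^2}\xi\Bigr|\le\kappa\qquad\text{w.o.p.}
\end{equation}
To see this, condition $\xi(a)$ on $\eta\cap Q_{\ep^{-1/2}}(a)$ and apply the moment inequality for independent sums.

\subsection{The Poincar\'e inequality}

We coarsen functions as in~\cite{AD,AV}. Fix a smooth radial probability density $\zeta$ supported in the unit disk, and let $\zeta_r:=r^{-2}\zeta(\cdot/r)$. Let $\pi(a)$ be the point of $\eta_*$ nearest to $a$. For $u:\eta_*\to\C$, define
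\[
[u]:=\zeta*(u\circ\pi),\qquad g_u(a):=\operatorname*{osc}_{\eta_*\cap Q_{\X(a)/10}(a)}u,\qquad m(a):=\sum_{x\in\eta_*}\deg(x)\zeta(a-x).
\]
By (G1), we have $m\le C\X^4$ and
\begin{equation}\label{e.coarse}
|\nabla[u](a)|+\max_{x\in\eta_*,\,|x-a|\le1}|u(x)-[u](a)|\le Cg_u(a).
\end{equation}
By (G1), (G2) and Cauchy--Schwarz, $g_u(a)^2$ is at most $C\X(a)^2$ times the sum of $|\nabla u|^2$ over the edges in $Q_{\X(a)}(a)$. Since $\langle a\rangle^{-3}$ is integrable, it follows that
\begin{equation}\label{e.g}
\int_U\X^{-5}g_u^2\le C\sum_{x\sim y\text{ in }U^+}|\nabla u|^2,\qquad U^+:=\bigcup_{a\in U}Q_{\X(a)}(a).
\end{equation}
Let $Q$ be a square of side $r\ge1$, and $\widetilde Q$ the concentric square of side $r+2$. By~\eqref{e.coarse}, $\|u-t\|_Q^2\le C\int_{\widetilde Q}m\,(g_u^2+|[u]-t|^2)$. H\"older's inequality and the Sobolev--Poincar\'e inequality for $W^{1,3/2}\subset L^6$ give
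\begin{equation}\label{e.poinc}
\inf_{t\in\C}\|u-t\|_Q^2\le Cr^2K_Q\int_{\widetilde Q}\X^{-5}g_u^2,\qquad K_Q:=r^{-2}\Bigl(\sup_{\widetilde Q}\X^9+\|\X^4\|_{L^{3/2}(\widetilde Q)}\|\X^5\|_{L^3(\widetilde Q)}\Bigr).
\end{equation}
All moments of $K_Q$ are bounded uniformly in $Q$.

\begin{lemma}\label{l.schatten}
For $1\le M\le1/\ep$, divide $\cu_b$ into $M^2$ equal squares, and let $\Pi_{b,M}$ be the projection onto the span of their indicators. For $E\le e_{N+1}B$ and $1\le q<\infty$,
\[
\E\bigl[\|(1_{\cu_b}-\Pi_{b,M})P_E\|^q\bigr]^{1/q}\le C_q\langle b\rangle M^{-3/4},\qquad\E\|1_{\cu_b}P_E\|_{S_3}^q\le C_q .
\]
\end{lemma}

\begin{proof}
Let $u=P_Eu$ be a unit vector, so that $\sum|\nabla_Bu|^2\le CB$. On an edge, $|\theta_{xy}|\le B|x|$. Hence the right side of~\eqref{e.g} with $U=\widetilde\cu_b$ is at most $CB\langle b\rangle^2(1+\ep\sup_U\X)^2$. Now sum~\eqref{e.poinc} over the small squares. The maximum of the $M^2$ variables $K_Q$ is $O(M^{1/2})$ in every $L^q(\P)$, which gives the first bound.

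For the second we may take $b=0$. The $k$th singular value of $1_{\cu_0}P_E$ is at most $\|(1_{\cu_0}-\Pi_{0,M})P_E\|$ when $k>M^2$, and it vanishes when $k>|\eta\cap\cu_0|$. The sum of the cubes is therefore bounded in $L^q(\P)$ by $C_q(\sum_MM^{1-9/4}+\ep^{-2+9/4})$.
\end{proof}

\subsection{The homogenized coefficient}\label{ss.coef}

Let $\mathbb L^q$ be the space of stationary antisymmetric $\R^2$-valued fields $F(x,y)$ on the edges of $\eta_*$, with norm $(\E\sum_{x\in[0,1)^2}\sum_{y\sim x}|F|^q)^{1/q}$. Consider the fields $y-x+\nabla\chi(x,y)$, where $\chi$ is bounded, stationary and determined by $\eta$ within a finite range. Let $j$ be the element of least norm in their $\mathbb L^2$ closure. Then $\dv j(x):=\sum_{y\sim x}j(x,y)=0$, and $j$ is the gradient of the harmonic coordinates. By isotropy,
\[
\tfrac12\,\E\sum_{x\in\eta_*\cap[0,1)^2}\sum_{y\sim x}j(x,y)\otimes(y-x)=\bar a\,\mathrm{Id}.
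\]
The homogenized conductivity $\bar a$ is positive for every $\lambda>\lambda_c$~\cite{AV}. We set $\bar m:=\E[m(0)]$ and $\mathsf D:=\bar a/\bar m$.

We use the large-scale Lipschitz estimate~\cite[Theorems 1.1 and 6.3]{AV} in the following form. There is a random variable $\mathcal Y$, with finite moments of all orders, such that every harmonic function $u$ on $\eta_*$ satisfies
\[
\sum_{x\in\eta_*\cap Q_1}\sum_{y\sim x}|\nabla u|^2\le\mathcal Y\,\limsup_{r\to\infty}\,r^{-4}\inf_t\|u-t\|_{Q_r}^2 .
\]
For the harmonic coordinates, the upper limit is bounded by a constant, by~\eqref{e.g}, \eqref{e.poinc} and the ergodic theorem. Thus $j\in\mathbb L^4$.

\section{Convergence to the Landau Hamiltonian}

Let $\A(x):=\frac12(-x_2,x_1)$ and $\bar H:=\mathsf D(-i\nabla-\A)^2$. This operator is essentially self-adjoint on $C_c^\infty(\R^2)$, with spectrum $\{e_n:n\ge1\}$. Let $\bar P_n$ be the projection onto its first $n$ levels.

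\begin{proposition}\label{p.hom}
\emph{(a)} Let $Z\subset\C\setminus\{e_n:n\ge1\}$ be compact. There exists $K$ such that, w.o.p., for all $z\in BZ$ and all $u:\eta_*\to\C$,
\begin{equation}\label{e.localgap}
\|u\|_{Q_{K/\ep}}\le\tfrac16\|u\|_{Q_{3K/\ep}}+KB^{-1}\|(H-z)u\|_{Q_{3K/\ep}} .
\end{equation}
\emph{(b)} If $Q,Q'$ are squares and $E=E(\ep)\in J_n$, then $\ep^2\langle1_{Q/\ep},P_E1_{Q'/\ep}\rangle\to\bar m\langle1_Q,\bar P_n1_{Q'}\rangle$ in probability as $\ep\to0$.
\end{proposition}

Say that $u^\ep\rightharpoonup u_0$ in $U$ if $\ep^2\langle v(\ep\cdot),u^\ep\rangle\to\bar m\int\bar vu_0$ for every $v\in C_c(U)$. The next lemma uses oscillating test functions. Its proof is arranged so that only quasi-local fields are averaged, which is what gives overwhelming probability.

\begin{lemma}\label{l.hom}
There are events $\Omega_\ep$ of overwhelming probability with the following property. Let $U$ be an open square or the plane. Take a sequence $\ep\to0$, configurations in $\Omega_\ep$, and functions $u^\ep$ such that $\ep\|u^\ep\|_{U/\ep}+\ep\|B^{-1}Hu^\ep\|_{U/\ep}$ is bounded. Along a subsequence, $u^\ep\rightharpoonup u_0$ and $B^{-1}Hu^\ep\rightharpoonup\bar Hu_0$ in $U$, and $\ep^2\|u^\ep\|_{Q/\ep}^2\to\bar m\int_Q|u_0|^2$ for every square $Q\Subset U$.
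\end{lemma}

\begin{proof}
Only countably many quasi-local fields occur below. By~\eqref{e.lln} and a diagonal argument, we can choose $\Omega_\ep$ so that the averages of these fields and their powers converge on all rational squares, along every such sequence. In particular, along a subsequence, $u=u^\ep$ and $B^{-1}Hu$ have weak limits $u_0,f_0\in L^2(U)$, and the norms are lower semicontinuous. All estimates below are on dilates by $1/\ep$ of compact subsets of $U$.

\emph{Step 1. Compactness.} Testing $Hu$ with $\varphi(\ep\cdot)^2u$, for a cutoff $\varphi$, gives the Caccioppoli bound $\sum|\nabla_Bu|^2\le C$. As $|\theta_{xy}|\le C\ep$, also $\sum|\nabla u|^2\le C$. The average of $\X^{20}$ is bounded, so $\sup\X^9=o(1/\ep)$. Now~\eqref{e.g} gives
\begin{equation}\label{e.gu}
\|g_u\|_{L^{3/2}}\le C\ep^{-1/3},\qquad\ep^2\int m\,g_u^2\to0 .
\end{equation}
Put $\tilde u:=[u](\cdot/\ep)$. By~\eqref{e.coarse}, both $\|\nabla\tilde u\|_{L^{3/2}}$ and $\int m(\cdot/\ep)|\tilde u|^2$ are locally bounded. A subsequence of $\tilde u$ therefore converges weakly in $W^{1,3/2}_{\rm loc}$ and strongly in $L^4_{\rm loc}$. Since $m(\cdot/\ep)\rightharpoonup\bar m$ in $L^2_{\rm loc}$, the limit is $u_0$ and the norms converge as claimed.

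\emph{Step 2. The test function.} For $r\ge1$, put $u_r:=\zeta_r*[u]$. By~\eqref{e.coarse},
\begin{equation}\label{e.ur}
|u(x)-u_r(x)|\le C_r\int_{|a-x|\le r}g_u(a)\,da .
\end{equation}
For $F\in\mathbb L^4$, define
\[
\mathbf a_F(a):=\tfrac12\sum_{x\sim y}F(x,y)\otimes(y-x)\int_0^1\zeta_r\bigl(x+t(y-x)-a\bigr)dt,\qquad d_F(a):=C_r\sum_{|x-a|\le r}|\dv F(x)| .
\]
Fix a rational $\kappa>0$. Choose $\chi$ with $\|y-x+\nabla\chi-j\|_{\mathbb L^2}\le\kappa$. By the ergodic theorem, choose $r$ with $\|\mathbf a_j-\bar a\,\mathrm{Id}\|_{L^3(\P)}\le\kappa$. Finally choose a bounded finite-range field $F$ so close to $j$ in $\mathbb L^4$ that
\[
\|F-j\|_{\mathbb L^2}+\|\mathbf a_F-\mathbf a_j\|_{L^3(\P)}+\|d_F\|_{L^3(\P)}\le\kappa .
\]
Given $v\in C_c^\infty(U)$, set $w:=(\nabla-i\A)v$ and $v^\ep(x):=v(\ep x)+\ep\chi(x)\cdot w(\ep x)$. Then $\nabla_Bv^\ep=\ep(y-x+\nabla\chi)\cdot w(\ep x)+O(\ep^2)$. Consequently
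\[
|\langle v^\ep,Hu\rangle-\mathcal I(u)|\le C\kappa+o(1),\qquad\mathcal I(h):=\frac\ep2\sum_{x\sim y}\bar w(\ep x)\cdot F(x,y)\,\nabla_Bh(x,y).
\]

\emph{Step 3. The limit equation.} By antisymmetry of $F$,
\[
\mathcal I(h)=-\ep\sum_xh(x)\bigl(\bar w(\ep x)\cdot\dv F(x)+O(\ep\deg x)\bigr).
\]
Using~\eqref{e.gu} and~\eqref{e.ur}, we get $|\mathcal I(u-u_r)|\le C\ep\|g_u\|_{L^{3/2}}\|d_F\|_{L^3}+o(1)\le C\kappa+o(1)$. For the smooth part we use
\[
\nabla_Bu_r(x,y)=\int_0^1e^{-it\theta_{xy}}(y-x)\cdot\bigl((\nabla-iB\A)u_r\bigr)\bigl(x+t(y-x)\bigr)\,dt .
\]
The phase is $1+O(\ep)$. On the fixed scale $r$, the functions $w(\ep\cdot)$ and $B\A$ vary by $O(\ep)$ and $O(\ep^2)$ respectively. Hence
\[
\mathcal I(u_r)=\int\bar w\cdot\mathbf a_F(\cdot/\ep)\,(\nabla-i\A)\tilde u+o(1).
\]
By H\"older's inequality, this is within $C\kappa+o(1)$ of $\bar a\int\bar w\cdot(\nabla-i\A)u_0$. On the other hand, $\langle v^\ep,Hu\rangle\to\bar m\int\bar vf_0$. Sending $\kappa\to0$ gives $\bar Hu_0=f_0$.
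\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.hom}]
Applying the resolvent of $\bar H$ to a cutoff of $u_0$ and using Caccioppoli's inequality, we have, for $z\in Z$ and $K\ge1$,
\[
\|u_0\|_{L^2(Q_K)}\le C_Z\bigl(K^{-1}\|u_0\|_{L^2(Q_{3K})}+\|(\bar H-z)u_0\|_{L^2(Q_{3K})}\bigr).
\]
Take $K>6C_Z$. If~\eqref{e.localgap} failed along a sequence in $\Omega_\ep$, we could normalize $\ep\|u\|_{Q_{K/\ep}}=1$. Lemma~\ref{l.hom} would then give a nonzero limit contradicting the last display. This proves (a).

For (b), apply the lemma to $(B^{-1}H-z)^{-1}1_{Q'/\ep}$ with $z\notin\R$. The limit must be $(\bar H-z)^{-1}1_{Q'}$. The corresponding spectral measures therefore converge vaguely. They are supported in $[0,\infty)$, and the limit has no mass near $J_n/B$. The claim follows by polarization.
\end{proof}

\section{Unique continuation and resonances}

Membership in $\eta_*$ is not a local property. In this section and the next, we therefore let $H$ act on the set $V\supset\eta_*$ of points whose components have diameter at least $1/\ep$. This only adds finite direct summands. We call an energy \emph{admissible} if it lies in $B[\delta,e_{N+1}]$.

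\subsection{Free sites and regular tiles}

A point $x$ is a \emph{free site} if it belongs to a triangle $\{x,y,y'\}$ with $\deg y=\deg y'=2$. Let $\F$ be the set of free sites. The set $\F\cap\eta_*$ has positive density. Indeed, with positive probability the points outside a large disk have an infinite component at distance less than one from the disk. Given those points, with positive probability the points inside form a chain which leads from that component to a triangle at the center.

Let $\rho$ be a large integer and $R:=\rho^5$. The \emph{tiles} are the squares $Q_{R/2}(a)$ with $a\in R\Z^2$.

\begin{definition}[Regular tile]
The tile centered at $a$ is \emph{regular} if:
\begin{enumerate}
\item each square $Q_1(b)$ with $b\in Q_{4R}(a)$ contains at most $\rho$ points;
\item each $x\in\eta\cap Q_{2R}(a)$ whose component has diameter at least $\rho$ is joined to a free site by a path in $Q_\rho(x)$.
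\end{enumerate}
\end{definition}

Regularity is determined by $\eta\cap Q_{5R}(a)$. Its probability tends to one as $\rho\to\infty$, by (G2) and by~\eqref{e.lln} applied at scale $\rho$ to the density of $\F\cap\eta_*$. An \emph{island} is a maximal connected union of irregular tiles, where tiles sharing a corner count as adjacent. We fix $\rho=\rho(\lambda)$ large. By a Peierls argument, the diameters of islands have exponential tails. The \emph{observable set} and its seminorm are
\[
O:=V\cap\bigcup_{a\text{ regular}}Q_R(a),\qquad|u|_A:=\|u\|_{O\cap A}.
\]
An edge of $V$ with an endpoint in a regular tile has both endpoints in $O$. Therefore, if $D$ is a union of regular tiles and whole islands,
\begin{equation}\label{e.comm}
\partial_D:=[H,1_D]\qquad\text{satisfies}\qquad\partial_D=1_O\,\partial_D\,1_O .
\end{equation}

\subsection{Unique continuation}

\begin{lemma}\label{l.uc}
For each regular tile there is a polynomial $p_a$, determined by $\eta\cap Q_{5R+1/\ep}(a)$, such that for all $E\in[0,2]$ and $u:V\to\C$,
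\begin{equation}\label{e.uc}
|p_a(E)|\,\|u\|_{Q_R(a)}\le\|(H-E)u\|_{Q_{2R}(a)}+\|u\|_{\F\cap Q_{3R}(a)} .
\end{equation}
For admissible $E$ and $t>0$, we have $\P[\,a\text{ is regular and }|p_a(E)|\le t\,]\le B^{-C}t^c$.
\end{lemma}

\begin{proof}
We may take $a=0$. Let $\mathsf M$ be the matrix of $u\mapsto\deg\cdot(H-E)u$, with rows indexed by $V\cap Q_{2R}$ and columns by $V\cap Q_{2R+1}$. Its diagonal entries are $(1-E)\deg x$, and its entry on an edge is $-e^{-i\theta_{xy}}$. Keep the graph fixed, but regard $E$ and the phases $\theta_{xy}=-\theta_{yx}$ as independent real variables. Call $(E,\theta)$ \emph{generic} if every minor of $\mathsf M$ which vanishes there vanishes identically. Generic points are dense.

In Steps 1 and 2, $(E,\theta)$ is generic, $\mathsf Mu=0$, and $u=0$ on $\F$. Let $S$ be the support of $u$, and $\partial S$ the set of its outside neighbors.

\emph{Step 1. For $r\le2R$, the submatrix with rows $A:=(S\cup\partial S)\cap Q_r$ and columns $S$ has independent rows.} Let $w$ be a left null vector, extended by zero outside $A$. The rank of the submatrix is locally constant, so $u|_S$ extends to a smooth family of right null vectors. Differentiate this relation in $\theta_{xy}$ and multiply on the left by $w$. We obtain, on every edge,
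\[
w(x)\,e^{-i\theta_{xy}}u(y)=w(y)\,e^{i\theta_{xy}}u(x).
\]
Taking $x\in\partial S$ and $y\in S$ shows that $w=0$ on $\partial S$. Taking $x,y\in S$ shows that the support $T\subset S$ of $w$ has no neighbor in $S\setminus T$. Hence $\mathsf M_{T\times T}\,u|_T=0$. If $T$ were nonempty, $\det\mathsf M_{T\times T}$ would vanish at our generic point. This is impossible, because it is a polynomial in $E$ with nonzero leading coefficient. Thus $w=0$.

\emph{Step 2. We have $u=0$ in $Q_R$.} Let $s(r):=|S\cap Q_r|$. The rows in Step~1 are supported in $S\cap Q_{r+1}$, so
\[
|\partial S\cap Q_r|\le s(r+1)-s(r).
\]
Each $x\in S\cap Q_{r-\rho}$ is joined within $Q_\rho(x)$ to a zero of $u$, so $Q_\rho(x)$ meets $\partial S$. A given point of $\partial S$ serves at most $C\rho^3$ points $x$. Therefore $s(r+1)\ge(1+c\rho^{-3})\,s(r-\rho)$. Iterating about $\rho^4$ times gives $e^{c\rho}s(R)\le s(2R)\le C\rho^{11}$. The constants here are absolute, so $s(R)=0$ if $\rho$ is large.

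\emph{Step 3. Proof of~\eqref{e.uc}.} Delete from $\mathsf M$ the columns in $\F$, and call the result $\mathsf M'$. Let $p(E,\theta)$ be a minor of $\mathsf M'$ of maximal size among those not identically zero. By Step~2, at a generic point, evaluation at any $x\in(V\cap Q_R)\setminus\F$ is a combination of the rows of $\mathsf M'$ occurring in that minor. By Cramer's rule, $p\,u(x)$ is a combination of the entries of $\mathsf M'u$ whose coefficients are cofactors. This identity holds for every $u$, and by continuity for every $(E,\theta)$. Only finitely many graphs with marked subsets can occur, so the cofactors are bounded. This gives~\eqref{e.uc}, with $p_a$ a small constant times $p$ evaluated at the true phases.

\emph{Step 4. The true phases.} Fix one of these graphs, with $k$ vertices. For $z\in(\R^2)^k$, let $f(E,z)$ be the value of $p$ at $\theta_{xy}=\frac12z_x\wedge z_y$. The quadratic forms $z_x\wedge z_y$, indexed by unordered pairs, are linearly independent. Exponentials of distinct quadratic forms are linearly independent, as one sees by restricting to a generic line. Hence $f\not\equiv0$.

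Write $f=E^lh(E,z)$, with $h$ analytic and $h(0,\cdot)\not\equiv0$. Some directional derivative of $h(0,\cdot)$, of some order, is nonzero at the origin. Its real or imaginary part stays away from zero for $(E,z)$ near $(0,0)$. The one-dimensional sublevel set estimate, applied along that direction, gives $|\{z:|z|\le c,\ |h(E,z)|\le t\}|\le Ct^c$ for all small $E$. The true phases correspond to $z_x=\ep x$. The expected number of $k$-tuples of Poisson points in $Q_{3R}$ with $|f|\le t$ is thus at most $C\lambda^kB^{-k}(t/E^l)^c$. We sum over the graphs and use $E\ge\delta B$.
\end{proof}

\subsection{Averaging over a flux}

Let $\Lambda$ be a square or the plane. Write $H_\Lambda$ for the compression of $H$ to $V\cap\Lambda$, and $G_\Lambda(z):=(H_\Lambda-z)^{-1}$, extended by zero. For the plane we drop the subscript.

Let $x$ be a free site whose triangle $\{x,y,y'\}$ lies in $\Lambda$. The flux through the triangle is $\Phi=\frac B2(y-x)\wedge(y'-x)$, and we put $\tau:=\sin^2(\Phi/2)$. The block of $H$ on $\{y,y'\}$ has eigenvalues $\frac12$ and $\frac32$. The Schur complement formula gives
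\begin{equation}\label{e.schur}
-\frac1{G_\Lambda(x,x;z)}=z-1+\Sigma(z)+\frac1{\deg x}\Bigl(\frac{1-\tau}{\frac12-z}+\frac\tau{\frac32-z}\Bigr).
\end{equation}
Here $\Sigma$ is the Stieltjes transform of a positive measure. It does not change when $y'$ moves among the positions adjacent exactly to $x$ and $y$.

Let $z=E+is$ with $E,s\in(0,\frac1{16}]$, and put $h(s):=s+\Im\Sigma(z)$. The imaginary part of~\eqref{e.schur} is comparable to $h(s)$. The real part is affine in $\tau$, with slope of modulus at least $c/\deg x$. Hence, for some real $\tau_0(z)$ and with $C$ depending on $\deg x$,
\begin{equation}\label{e.lorentz}
\Im G_\Lambda(x,x;E+is)\le\frac{C\,h(s)}{h(s)^2+(\tau-\tau_0)^2}.
\end{equation}
By the Mecke formula, the expectation of a sum over such triangles is $\lambda$ times the expectation of a sum over $x\sim y$ of an integral over $y'$. To evaluate it we use the elementary bound
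\begin{equation}\label{e.area}
\bigl|\{y':|y'-x|\le1,\ \tau\in\mathcal T\}\bigr|\le\frac{C|\mathcal T|^{1/2}}{B|x-y|}\qquad\text{for }\mathcal T\subset[0,1].
\end{equation}

\begin{lemma}\label{l.null}
Let $\mu_x$ be the spectral measure of $\delta_x$ for $H$.

\emph{(a)} Assign to each triangle as above a Borel set $\mathcal N\subset(0,\frac1{16})$ depending measurably on $(x,y,\eta\setminus\{y'\})$. Almost surely, $\mu_x(\mathcal N)=0$ whenever $|\mathcal N|=0$.

\emph{(b)} Let $E$ be admissible. Almost surely, the range of $1_{\{E\}}(H)$ consists of functions vanishing on $O$, and $1_{\{E\}}(H)$ commutes with the indicator of every island.
\end{lemma}

\begin{proof}
The integral of~\eqref{e.lorentz} over $\tau$ is bounded, so $\int_0^1\mu_x\,d\tau$ is absolutely continuous on $(0,\frac1{16})$. Part (a) follows from~\eqref{e.area} and the Mecke formula. With $\mathcal N=\{E\}$, it shows that eigenfunctions of energy $E$ vanish on $\F$. They then vanish on $O$ by Lemma~\ref{l.uc}. By~\eqref{e.comm}, their restrictions to islands are again eigenfunctions.
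\end{proof}

Let $(E_k,\psi_k)$ be orthonormal eigenpairs of $H_{Q_{2L}(a)}$. With the convention $0/0=0$, define
\[
\mathcal S_L(a):=\sum_k\frac{|\psi_k|_{Q_L(a)}^2}{|E_k-E|}.
\]
An eigenfunction hidden in an island does not contribute to this sum.

\begin{proposition}[Wegner estimate on the observable set]\label{p.wegner}
For admissible $E$, $L\ge10R$ and $t\ge1$, we have $\P[\mathcal S_L(a)>t]\le(L/B)^Ct^{-c}$.
\end{proposition}

\begin{proof}
Let $\Lambda=Q_{2L}(a)$ and $n_\Lambda:=|\eta\cap\Lambda|$. For $x\in\F$, put $S_x:=\sum_k|\langle\delta_x,\psi_k\rangle|^2/|E_k-E|$. Applying~\eqref{e.uc} to each $\psi_k$ gives
\[
\mathcal S_L(a)\le C\sum_b|p_b(E)|^{-2}\Bigl(n_\Lambda+\sum_{x\in\F\cap Q_{3R}(b)}S_x\Bigr),
\]
where $b$ runs over the regular tiles for which $Q_R(b)$ meets $Q_L(a)$. The free sites appearing here have bounded degree. By Lemma~\ref{l.uc}, it remains to bound the tail of $S_x$.

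We have $S_x\le C+C\sum_{l\ge4}\Im G_\Lambda(x,x;E+i2^{-l})$. By~\eqref{e.lorentz},
\[
\int_0^1S_x^{1/3}\,d\tau\le C+C\sum_{l\ge4}\phi\bigl(h(2^{-l})\bigr),\qquad\phi(h):=\min(h,1/h)^{1/3}.
\]
The function $\phi$ is subadditive. The function $h(s)$ is the sum of $s$ and at most $n_\Lambda$ terms $\alpha s/(\beta^2+s^2)$. Along $s=2^{-l}$, each term is comparable to a geometric sequence of ratio $2^{\pm1}$ on either side of $s=|\beta|$. Each therefore contributes at most $C$ to the sum, and $\int_0^1S_x^{1/3}d\tau\le Cn_\Lambda$.

By Markov's inequality, \eqref{e.area} and the Mecke formula, the expected number of these free sites with $S_x>t$ is at most $CL^3B^{-1}t^{-1/6}$. Here we used that $|x-y|^{-1}$ is locally integrable in the plane. A union bound completes the proof.
\end{proof}

\section{Iteration and localization}

Fix $E\in J_n$; all estimates are uniform in this choice. Let $\Gamma$ be the positively oriented boundary of the rectangle $[-B,E]+i[-B,B]$, with the point $E$ removed. For $t\ge0$ and $z\in\Gamma$, we have $|t-z|\ge c|t-E|$ and $\int_\Gamma|t-z|^{-2}|dz|\le C/|t-E|$.

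\subsection{The multiscale argument}

Let $L_k:=10^{4k}\lceil\ep^{-4}\rceil$.

\begin{definition}[Good and nonresonant boxes]
Let $L\ge L_0$. The box $Q_L(a)$ is \emph{good} if, for every $z\in\Gamma$ and every $u$ with $(H-z)u=0$ in $Q_{3L}(a)$,
\[
|u|_{Q_L(a)}\le e^{-\sqrt L}\,|u|_{Q_{3L}(a)} .
\]
It is \emph{nonresonant} if $\mathcal S_L(a)\le e^{L^{1/4}}$ and every island meeting it has diameter at most $L/10$.
\end{definition}

Goodness is determined by $\eta\cap Q_{4L}(a)$. By Proposition~\ref{p.wegner}, a box is resonant with probability at most $\exp(-cL^{1/4})$.

To a nonresonant box we attach the square $\Lambda:=Q_{2L}(a)$ and the union $D$ of all tiles and islands which meet $Q_{L/2}(a)$. By~\eqref{e.comm}, the matrix $\partial_D$ is supported in $O\cap Q_L(a)\setminus Q_{L/3}(a)$. Expanding in eigenfunctions gives
\begin{equation}\label{e.nr}
\sup_{z\in\Gamma}\|1_{O\cap Q_L(a)}G_\Lambda(z)1_{O\cap Q_L(a)}\|+\int_\Gamma\|G_\Lambda(z)1_{O\cap Q_L(a)}\|^2\,|dz|\le Ce^{L^{1/4}} .
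\end{equation}
If $(H-z)u=f$ in $D$, then
\begin{equation}\label{e.gre}
1_Du=G_\Lambda(z)\bigl(1_Df+\partial_Du\bigr).
\end{equation}
When $f$ is supported in $O$, it follows that
\begin{equation}\label{e.cross}
|u|_{Q_{L/2}(a)}\le Ce^{L^{1/4}}\bigl(\|f\|+|u|_{Q_L(a)\setminus Q_{L/3}(a)}\bigr).
\end{equation}

\begin{proposition}\label{p.msa}
If $\ep$ is small, then $q_k:=\sup_a\P[Q_{L_k}(a)\text{ is not good}]\le L_k^{-1000}$ for all $k\ge0$.
\end{proposition}

\begin{proof}
We write the argument for boxes centered at the origin.

\emph{Step 1. The initial scale.} The following hold w.o.p.\ in $Q_{4L_0}$. The sets $V$ and $\eta_*$ agree. The estimate~\eqref{e.localgap} holds for $z\in\Gamma$ around every point of $(2K/\ep)\Z^2$. Every island has diameter at most $\ep^{-1/100}$, and the sum of its degrees is at most $\ep^{-1/10}$.

Let $(H-z)u=0$ in $Q_{3L_0}$. By~\eqref{e.localgap}, the norm of $u$ on a grid square is at most half of its largest norm on the nine squares around and including it. Iteration gives $\|u\|_{Q_{L_0}}\le L_0e^{-c\ep L_0}\|u\|_{Q_{2L_0}}$.

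It remains to pass to the seminorm. Let $Y$ be an island meeting $Q_{2L_0}$. It contains no component of $V$, so each of its vertices has a path to the outside. Summing $|\nabla|h||\le|\nabla_Bh|$ along these paths shows that $\langle h,Hh\rangle\ge\ep^{1/5}\|h\|^2$ for $h$ supported in $Y$. Since $|z|\le C\ep^2$ and $(H-z)1_Yu=\partial_Yu$, we get $\|u\|_Y\le C\ep^{-1/5}|u|_{Q_{3L_0}}$. Thus $\|u\|_{Q_{2L_0}}\le L_0^2|u|_{Q_{3L_0}}$. As $\ep L_0\ge L_0^{3/4}$, the box is good.

\emph{Step 2. The induction.} Let $L=L_k$ and $L'=L_{k+1}$, and consider the boxes $Q_L(a)$ with $a\in2L\Z^2\cap Q_{3L'}$. Assume that all the boxes $Q_{33L}(a)$ are nonresonant, and that any two bad boxes have centers within $\ell^\infty$ distance $8L$. By independence, this fails with probability at most $Cq_k^2+C\exp(-cL^{1/4})$. That is at most $(L')^{-1000}$ when $L_0$ is large.

Let $(H-z)u=0$ in $Q_{3L'}$, and let $\omega(t)$ be the maximum of $|u|_{Q_L(a)}$ over the centers with $|a|_\infty\le t$. Suppose $|a|_\infty\le t\le\frac52L'$. If $Q_L(a)$ is good, then $|u|_{Q_L(a)}\le3e^{-\sqrt L}\omega(t+2L)$. If it is bad, then $Q_{33L}(a)\setminus Q_{11L}(a)$ is a union of good boxes, and we apply~\eqref{e.cross} to $Q_{33L}(a)$. In both cases,
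\[
\omega(t)\le e^{-\sqrt L/2}\,\omega(t+50L).
\]
Applying this $300$ times from $t=L'$ gives $|u|_{Q_{L'}}\le Ce^{-150\sqrt L}|u|_{Q_{3L'}}$. Since $\sqrt{L'}=100\sqrt L$, the box $Q_{L'}$ is good.
\end{proof}

\subsection{The Fermi projection and the Green's function}

\begin{proposition}\label{p.decay}
\emph{(a)} For every $E\in J_n$ and $b\in\Z^2$, the Fermi projection on $\eta_*$ satisfies
\begin{equation}\label{e.fermi}
\E\|1_{\cu_b}P_E1_{\cu_0}\|_{S_2}^4\le C\langle b\rangle^{-100}.
\end{equation}
\emph{(b)} Almost surely, for almost every $E\in J_n$, there are $C,c>0$ such that
\begin{equation}\label{e.tempered}
\sup_{z\in\Gamma}|G(x,y;z)|\le C\exp\bigl(C|y|^{1/10}-c|x-y|^{1/2}\bigr)\qquad\text{for all }x,y .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The observable set.} Let $L=L_k$. Let $\mathcal G_k(a)$ be the event that $Q_L(a)$ and $Q_{15L}(a)$ are nonresonant, and that $Q_{L_l}(a+a')$ is good for all $l\ge k$ and $a'\in2L_l\Z^2$ with $6L_l\le|a'|_\infty\le6L_{l+1}$. It fails with probability at most $CL^{-1000}$.

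On this event, let $u=G(z)f$, where $f$ is supported in $O\cap Q_L(a)$. The good boxes cover the complement of $Q_{5L}(a)$, so $|u|_{\R^2\setminus Q_{5L}(a)}\le Ce^{-\sqrt L}|u|_{\R^2}$. Insert this in~\eqref{e.cross} for $Q_{15L}(a)$ and absorb the finite quantity $|u|_{\R^2}$. For all $z\in\Gamma$, we obtain
\begin{equation}\label{e.GOO}
\|1_OG1_{O\cap Q_L(a)}\|\le e^{3L^{1/4}},\qquad\|1_{O\setminus Q_{5L}(a)}G1_{O\cap Q_L(a)}\|\le e^{-\sqrt L/2}.
\end{equation}
On $\mathcal G_k(a)\cap\mathcal G_k(a')$, let $D,\Lambda$ and $D',\Lambda'$ be attached to $Q_L(a)$ and $Q_L(a')$. The identity~\eqref{e.gre} and its adjoint give
\begin{equation}\label{e.DD}
1_DG1_{D'}=G_\Lambda1_D1_{D'}+G_\Lambda\partial_D1_{D'}G_{\Lambda'}+G_\Lambda\,\partial_DG\partial_{D'}^*\,G_{\Lambda'} .
\end{equation}
If $|a-a'|_\infty\ge7L$, the first two terms vanish and $\|\partial_DG\partial_{D'}^*\|\le Ce^{-\sqrt L/2}$.

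\emph{Step 2. Large distances.} As a strong principal value,
\[
-\frac1{2\pi i}\int_\Gamma G(z)\,dz=P_E-\tfrac121_{\{E\}}(H).
\]
The last projection commutes with $1_D$, by Lemma~\ref{l.null}(b). Integrate~\eqref{e.DD}, using Cauchy--Schwarz and~\eqref{e.nr}. For $|a-a'|_\infty\ge7L$, this gives $\|1_DP_E1_{D'}\|\le e^{-\sqrt L/3}$. If $|b|_\infty\ge7\ep L_0$, choose $k$ with $7L_k\le|b|_\infty/\ep<7L_{k+1}$. We find
\begin{equation}\label{e.fermiop}
\E\|1_{\cu_b}P_E1_{\cu_0}\|\le C\langle b\rangle^{-200}.
\end{equation}

\emph{Step 3. Short distances.} Let $|b|_\infty<7\ep L_0$ and $I:=[E-\delta B/2,E+\delta B/2]$. Iterate~\eqref{e.localgap} out to distance $\ep^{-2}$. W.o.p., for all $t\in I$ and $u\in\ell^2$,
\[
\|u\|_{\cu_0}\le CB^{-1}\|(H-t)u\|+e^{-c/\ep}\|u\| .
\]
Divide $I$ into $M=\lceil e^{c/\ep}\rceil$ equal intervals $I'$. Each satisfies $\|1_{\cu_0}1_{I'}(H)\|\le C/M$. By orthogonality, $\|1_{\cu_0}1_I(H)\|^2\le C/M$.

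We may therefore replace $P_E$ by $g(H/B)$, where $g$ is a smooth step function whose transition takes place in $I/B$. Expand $g(H/B)$ in Chebyshev polynomials of $1-H$. The $l$th polynomial has norm at most one and range at most $l$. Its coefficient is a Fourier coefficient of $\vartheta\mapsto g((1-\cos\vartheta)/B)$, so it is $O(\ep\langle\ep l\rangle^{-q})$ for every $q$. This proves~\eqref{e.fermiop} for the remaining $b$.

Finally, $\|T\|_{S_2}^4\le\|T\|\,\|T\|_{S_{3/2}}^3$ and $\|1_{\cu_b}P_E1_{\cu_0}\|_{S_{3/2}}\le\|1_{\cu_b}P_E\|_{S_3}\|1_{\cu_0}P_E\|_{S_3}$. Restricting to $\eta_*$ and using Lemma~\ref{l.schatten}, we obtain (a).

\emph{Step 4. Proof of (b).} For almost every $(\eta,E)$, the following holds for all large $L=L_k$ and all $a\in\Z^2$ with $|a|\le2L^{10}$: the event $\mathcal G_k(a)$ occurs, and $E$ is at distance at least $e^{-L^{1/4}}$ from the spectrum of $H_{Q_{2L}(a)}$. The first assertion is Borel--Cantelli in $\eta$. The second is Borel--Cantelli in $E$, since only $L^C$ eigenvalues are involved.

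By~\eqref{e.GOO} and~\eqref{e.DD}, we then have $|G(x,y;z)|\le e^{CL^{1/4}}$ for $|x|,|y|\le L^{10}$. If also $|x-y|_\infty\ge8L$, then $|G(x,y;z)|\le e^{-\sqrt L/3}$. Use the second bound, with $L$ comparable to $|x-y|$, when $|x-y|\ge C(1+|x|+|y|)^{1/10}$. Otherwise use the first, with $L$ comparable to $(1+|x|+|y|)^{1/10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.loc}]
The bound on $\M_3(P_E)$ follows from~\eqref{e.fermi}. For the spectral statement we adapt the argument of Simon and Wolff~\cite{SW}.

\emph{Step 1. Free sites.} Let $x$ be a free site with triangle $\{x,y,y'\}$. For $w\ne y,y'$, the ratio $G(w,x;z)/G(x,x;z)$ does not depend on the position of $y'$. For $w=y,y'$ it is bounded near $J_n$. Let $\mathcal N$ be the set of $E\in J_n$ for which the ratio admits no bound $C\exp(-c|w|^{1/2})$ uniform in $z=E+is$ as $s\downarrow0$. Since $G(x,x;E+i0)\ne0$ for almost every $E$, \eqref{e.tempered} shows that $|\mathcal N|=0$. By Lemma~\ref{l.null}(a), $\mu_x(\mathcal N)=0$.

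Let $E\in J_n\setminus\mathcal N$ and $f:=-1/G(x,x;\cdot)$. Then
\[
|f'(E+is)|\le\frac{\Im f(E+is)}s=\frac{\|G\delta_x\|^2}{|G(x,x)|^2}\le C,
\]
so $f(E+is)=f_0+O(s)$ with $f_0$ real. If $f_0\ne0$, then $\Im G(x,x;E+is)\to0$, and such energies carry no $\mu_x$-mass. If $f_0=0$, then $E$ is an atom of $\mu_x$. Thus $\mu_x$ is pure point in $J_n$. Each eigenfunction $1_{\{E\}}(H)\delta_x$ is a multiple of the limit of the ratios, so it has the stated decay.

\emph{Step 2. Other sites.} Let $\mu$ be a continuous measure on $J_n$ dominating the continuous parts $\mu^c_{x,w}$ of all the spectral measures $\langle\delta_x,1_{\cdot}(H)\delta_w\rangle$ there. For $\mu$-almost every $E$, the densities $d\mu^c_{x,w}/d\mu(E)$, with $w$ fixed, are the coefficients of a solution of $Hu=Eu$. By Step~1, it vanishes on $\F$. We may discard the countably many eigenvalues of $H$ and roots of the polynomials $p_a$. Then $u=0$ on $O$ by~\eqref{e.uc}. Its restriction to an island would be an eigenfunction, so $u=0$. Hence there is no continuous spectrum in $J_n$.

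\emph{Step 3. The remaining eigenfunctions.} An eigenfunction orthogonal to those of Step~1 vanishes on $\F$. By Lemma~\ref{l.uc} and independence, almost surely no two polynomials $p_a,p_b$ with $|a-b|\ge C/\ep$ have a common root in $J_n$. The eigenfunction therefore vanishes on $O$ outside a bounded set. By~\eqref{e.comm}, it is a sum of finitely supported eigenfunctions.
\end{proof}

\section{The Hall conductance}

From now on $H$ acts on $\eta_*$. Identify $\R^2$ with $\C$, and let $\U$ be multiplication by $x/|x|$. For a projection $P$ such that $[\U,P]$ is compact, let $\Ind(P)$ be the Fredholm index of $P\U P$ on the range of $P$. We use two facts from~\cite{ASS}, each with a universal sign. First, if $P-\U P\U^*\in S_3$, then $\tr(P-\U P\U^*)^3=\pm\Ind(P)$. Second, with $k(x,y):=1-\U(x)\overline{\U(y)}$, Connes' area formula states that
\[
\int_{\R^2}k(x-a,y-a)\,k(y-a,z-a)\,k(z-a,x-a)\,da=\pm2\pi i\,(y-x)\wedge(z-x).
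\]
The next lemma is the index theorem of~\cite{BES}, which we prove here for the cluster.

\begin{lemma}\label{l.index}
Let $J$ be an interval, and suppose that $P=1_J(H)$ satisfies $\M_2(P)<\infty$. Almost surely, $[\U,P]\in S_3$ and $\sigma(P)=\pm\Ind(P)$, with a universal sign.
\end{lemma}

\begin{proof}
Let $A(x,y)=h(x-y)P(x,y)$ for a function $h$, and assume $\|A\|\le2$. The operator $T_A:=A-\U A\U^*$ has kernel $kA$. We claim that
\begin{equation}\label{e.S3}
\E\|T_A\|_{S_3}^3\le C\M_2(A).
\end{equation}
The function $k$ depends only on $w=\log(x/y)\in\C/2\pi i\Z$. Let $\varphi$ be smooth, equal to one on $\{|w|\le1\}$ and supported in $\{|w|\le2\}$. For $t\in(0,1]$, write $T_A=T'+T''$, where $T'$ has kernel $\varphi(w/t)kA$.

The Fourier transform of $w\mapsto\varphi(w/t)k$ on this cylinder has $L^1$ norm at most $Ct$. Thus $T'$ is a superposition of unitary conjugates of $A$, and $\|T'\|\le C_0t$. The kernel of $T''$ vanishes unless $|x|\le C|x-y|/t$, and $|k|\le2\min(1,|x-y|/|x|)$. By stationarity, $\E\|T''\|_{S_2}^2\le C\log(2/t)\M_2(A)$. The expected number of singular values of $T_A$ exceeding $2C_0t$ is therefore at most $Ct^{-2}\log(2/t)\M_2(A)$. Integrating against $t^2\,dt$ gives~\eqref{e.S3}.

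In particular, $\Ind(P)$ is defined. Translating $\U$ changes it by a compact operator, so $\Ind(P)$ is almost surely constant by ergodicity.

Now take $A_r(x,y)=h((x-y)/r)P(x,y)$, where $h$ is real, smooth, positive definite and compactly supported, with $h(0)=1$. Then $\|A_r\|\le1$, $A_r\to P$ strongly, and $\M_2(A_r-P)\to0$. By stationarity and the area formula, $\pm\E\tr T_{A_r}^3$ equals the right side of~\eqref{e.kubo} with $A_r$ in place of $P$. Let $r\to\infty$, using~\eqref{e.S3} for $A_r-P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.hall}]
By Lemma~\ref{l.index} and~\eqref{e.fermi}, $\sigma(P_E)$ is an integer. It therefore suffices to show that $\sigma(P_E)\to n$ along any sequence $\ep\to0$ with $E\in J_n$. Write $P=P_E$. By~\eqref{e.kubo},
\[
\sigma(P)=2\pi i\sum_{b,b'\in\Z^2}\E[t_{b,b'}],\qquad t_{b,b'}:=\ep^2\sum_{x\in\cu_0,\,y\in\cu_b,\,z\in\cu_{b'}}P(x,y)P(y,z)P(z,x)\,(y-x)\wedge(z-x).
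\]
The same formula for $\bar P_n$, with integrals over unit squares, defines numbers $\bar t_{b,b'}$. The classical value of the Hall conductance of $n$ Landau levels is $2\pi i\sum\bar t_{b,b'}=n$; see~\cite{BES,ASS}.

Each $t_{b,b'}$ is a sum of six traces $\tr(f_0Pf_1Pf_2P)$, where each $f_l$ is an affine function of $\ep x$ times the indicator of one of the three squares. By~\eqref{e.fermi}, $\E|t_{b,b'}|\le C\langle b\rangle^{-20}\langle b'\rangle^{-20}$. We need only show that $\E[t_{b,b'}]\to\bar t_{b,b'}$ for fixed $b,b'$.

Replace each $f_l$ by $f_l^M\Pi_{\cdot,M}$, where $f_l^M$ is the step function given by the values of $f_l$ at the centers of the $M^2$ small squares. By Lemma~\ref{l.schatten}, this changes $Pf_lP$ by $O(M^{-3/4})$ in operator norm, and the operators involved are bounded in $S_2$. Both statements hold in every $L^q(\P)$. The expected trace therefore changes by $O(M^{-3/4})$, uniformly in $\ep$. The new trace is a fixed polynomial in the matrix elements of $P$ between normalized indicators of small squares. These are bounded by one, and they converge to the matrix elements of $\bar P_n$ by Proposition~\ref{p.hom}(b). We let $\ep\to0$ and then $M\to\infty$, using that $\bar P_n$ has a smooth kernel.
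\end{proof}

\section{Delocalization}

\subsection{The bulk}

A jump of the Hall conductance does not by itself force transport. It could be carried by an infinitely degenerate eigenvalue, as it is for $\bar H$. Unique continuation excludes this.

\begin{proof}[Proof of Theorem~\ref{t.bulk}]
Write $I_n=[E_-,E_+]$.

\emph{Step 1.} We claim that there are no finite measure $\nu$ and exponent $\alpha>0$ such that
\begin{equation}\label{e.nu}
\M_2(1_J(H))\le\nu(J)^\alpha\qquad\text{for every interval or singleton }J\subset(E_-,E_+].
\end{equation}
Suppose there were. Partition $(E_-,E_+]$ into finitely many singletons and intervals, the intervals satisfying $4\pi\nu(J)^\alpha<1$. Lemma~\ref{l.index} applies to every piece. The intervals have index zero, because $|\sigma|\le4\pi\M_2$.

The singletons also have index zero. Indeed, the island at $x$ has diameter $o(|x|)$, so $\U$ is a compact perturbation of a unimodular function which is constant on islands. By Lemma~\ref{l.null}(b), that function commutes with $1_{\{E\}}(H)$.

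The index is additive over orthogonal projections which commute with $\U$ modulo compact operators. Hence $\Ind(P_{E_+})=\Ind(P_{E_-})$, contradicting Theorem~\ref{t.hall}.

\emph{Step 2.} Suppose $\sup_{I_n}\M_3(P_E)<\infty$. By Fatou's lemma, $\M_3(1_J(H))\le C$ for all $J$ as in~\eqref{e.nu}. H\"older's inequality gives $\M_2\le\M_0^{1/3}\M_3^{2/3}$. Since $J\mapsto\M_0(1_J(H))$ is a finite measure, this contradicts Step~1.

\emph{Step 3.} Consider the Hilbert space, with norm $\M_0^{1/2}$, of random matrices which transform like $H$ under translations. Left and right multiplication by $H$ are commuting bounded self-adjoint operators on it. Let $\mathsf m$ be the sum of the joint spectral measures of the vectors $[X_1,H]$ and $[X_2,H]$. Then
\[
\M_2(g(H))=\int\Bigl|\frac{g(s)-g(s')}{s-s'}\Bigr|^2d\mathsf m(s,s'),
\]
first for polynomials, by the Leibniz rule, and then for $g\in C^1$ by approximation.

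Suppose that the time averages in the theorem stay bounded along some sequence $T\to\infty$. Take $g(s)=e^{-its}f(s)$, average in $t$, and apply Fatou's lemma. We find that $\mathsf m$ gives no mass to the diagonal over $\{f=1\}$, and that $(f(s)^2+f(s')^2)|s-s'|^{-2}$ is integrable off the diagonal. Approximate $1_J$ pointwise and boundedly by smooth functions supported in $\{f=1\}$. This yields~\eqref{e.nu} with $\alpha=1$ and
\[
\nu(J):=\int_{s\ne s'}\frac{1_J(s)+1_J(s')}{|s-s'|^2}\,d\mathsf m,
\]
which again contradicts Step~1.
\end{proof}

\subsection{The half-plane}

\begin{proof}[Proof of Theorem~\ref{t.edge}]
Let $\widetilde H$ be the operator on $\ell^2(\eta_*)$ whose matrix is that of the magnetic Laplacian of the graph $\eta_*\cap\{x_2>0\}$. We extend it by the identity on isolated vertices and on the lower half-plane. It is unitarily equivalent to the direct sum of $H^+$ and finite matrices. The matrix $W:=H-\widetilde H$ is supported in $\{x_2\le2\}$.

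Put $w(x):=\langle x\rangle^{-2}$, and define the finite measure $\mu:=\tr(w\,1_\cdot(\widetilde H)\,w)$. It suffices to show that $\mu$ has positive density almost everywhere in $J_n$. If not, there is $E\in J_n$ such that
\begin{equation}\label{e.nodensity}
\mu([E-s,E+s])=o(s)\qquad\text{as }s\downarrow0 .
\end{equation}
By Fubini's theorem, we can choose $E$ so that also~\eqref{e.tempered} holds, $E$ is not an eigenvalue of $H$ or $\widetilde H$, and $P:=P_E$ has index $\pm n\ne0$. Let $\widetilde P$ and $\widetilde G$ be the Fermi projection and the resolvent of $\widetilde H$. By~\eqref{e.nodensity},
\begin{equation}\label{e.Gw}
\|\widetilde G(z)w\|_{S_2}\le C|z-E|^{-1/2}\qquad\text{for }z\in\Gamma .
\end{equation}
Call a kernel \emph{negligible} if it is bounded by $C\exp(-c|x|^{1/2}-c|y|^{1/2})$, uniformly in $z\in\Gamma$. This class is preserved by multiplication, on either side, by $w^{-1}$ and by kernels satisfying~\eqref{e.tempered}.

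\emph{Step 1.} Let $\mathcal C$ be the union of the cone $\{x_2\ge|x_1|\}$ and a large disk. By~\eqref{e.tempered}, $WG1_{\mathcal C}$ and $1_{\mathcal C}GW$ are negligible. The resolvent identity gives
\begin{equation}\label{e.cone}
\widetilde G1_{\mathcal C}=G1_{\mathcal C}+\widetilde GwK,\qquad1_{\mathcal C}\widetilde G=1_{\mathcal C}G+K'w\widetilde G,
\end{equation}
with $K,K'$ negligible. Integrating over $\Gamma$ and using~\eqref{e.Gw}, we see that $(\widetilde P-P)1_{\mathcal C}$ is compact.

\emph{Step 2.} Let $\varphi$ be a smooth real function of $x_1/|x|$, equal to $0$ where $x_1\ge|x|/2$ and to $1$ where $x_1\le-|x|/2$. We claim that $[\widetilde P,\varphi]$ is compact.

Let $1_+$ be the indicator of the upper half-plane. The matrix $T:=[\widetilde H,\varphi]$ is supported in $\mathcal C$, and it differs from $1_+[H,\varphi]$ in finitely many entries. The kernel $[G,1_+][H,\varphi]$ is negligible, so $GTG+1_+[G,\varphi]$ is negligible. Inserting~\eqref{e.cone} in $[\widetilde G,\varphi]=-\widetilde GT\widetilde G$ gives
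\[
[\widetilde G,\varphi]=1_+[G,\varphi]+K_0+\widetilde GwK_1+K_2w\widetilde G+\widetilde GwK_3w\widetilde G,
\]
with all $K_l$ negligible. We integrate over $\Gamma$. The first term yields a multiple of $1_+[P,\varphi]$, which is compact because $\varphi$ is a continuous function of $\U$. The next three are integrable in $S_2$, by~\eqref{e.Gw}.

The last term is integrable in $S_2$ away from $E$. It remains to show that its integral over $z=E+is$, $|s|<\kappa$, tends to zero in norm as $\kappa\to0$. Let $g$ be a unit vector with spectral measure $\mu_g$ for $\widetilde H$. By Cauchy--Schwarz,
\[
\|w\widetilde G(z)g\|^2\le\int\frac{|t-E|^{-1/2}}{|t-z|}\,d\mu(t)\,\int\frac{|t-E|^{1/2}}{|t-z|}\,d\mu_g(t).
\]
The first factor is $o(|s|^{-1/2})$, by~\eqref{e.nodensity}. The integral of the second against $|s|^{-1/2}ds$ is bounded by an absolute constant. Hence $\int_{-\kappa}^\kappa\|w\widetilde G(E+is)g\|^2ds\to0$, uniformly in $g$. Another application of Cauchy--Schwarz proves the claim.

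\emph{Step 3.} By Step~2, the operators $1+\widetilde P(e^{2\pi it\varphi}-1)\widetilde P$, for $0\le t\le1$, form a continuous path of Fredholm operators starting at the identity. They have index zero. Since $\widetilde P=1_+\widetilde P$, the endpoint is $1+\widetilde P(\U'-1)\widetilde P$, where $\U':=1+1_+(e^{2\pi i\varphi}-1)$.

The function $\U'-1$ is supported in $\mathcal C$. By Step~1, $1+P(\U'-1)P$ therefore has index zero as well. But $\U'$ is the composition of $\U$ with a continuous map of the circle of degree one, so this index equals $\Ind(P)\ne0$. This contradiction completes the proof.
\end{proof}

\end{document}
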